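\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{notat}[subsubsection]{Notation}
\newtheorem{constr}[subsubsection]{Construction}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\K}{\mathrm{K}}
\newcommand{\NK}{\mathrm{NK}}
\newcommand{\Ko}{\mathrm{K}^{(1)}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
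\newcommand{\C}{\mathbf{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Cofib}{Cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title[K-theory of von Neumann algebras]{Polynomial homotopy invariance in the K-theory of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Rosenberg's K-regularity conjecture for all von Neumann algebras, and for their closed ideals and quotients: adjoining polynomial variables does not change their algebraic K-theory in any degree.
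We obtain the same conclusion for a class of stably finite C*-algebras containing the UHF algebras, the irrational rotation algebras and the reduced C*-algebras of nonabelian free groups.
The proof uses a long exact sequence, in the coefficient bimodule, for the Nil groups of a regular coherent ring of characteristic zero.
\end{abstract}

\maketitle
\tableofcontents
\setlength{\parindent}{0em}
\parskip 0.6em

\section{Introduction}

The purpose of this paper is to show that the algebraic K-theory of a von Neumann algebra is invariant under polynomial homotopies, like that of a regular noetherian ring.
The role of the noetherian hypothesis is played by an $L^2$-estimate for the trace.

A ring $A$ is \emph{$\K_n$-regular} if the map $\K_n(A)\to\K_n(A[t_1,\dots,t_p])$ is bijective for every $p$, and \emph{K-regular} if this holds for every $n\in\Z$.
Write $\NK_n(A)$ for the cokernel when $p=1$.
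Rosenberg conjectured that every C*-algebra is $\K_0$-regular \cite{Ros}.
This is a statement about all of negative K-theory, since $\K_0$-regularity forces $\NK_n(A)=0$ for every $n\le 0$.
The conjecture is known for commutative algebras \cite{Ros,CT}.
At the opposite extreme it is known for stable \cite{Ros}, $\mathcal{O}_\infty$-stable \cite{Mah} and properly infinite algebras \cite{CP}, none of which has a tracial state.
We prove:

\begin{thmX}\label{thm:A}
Let $A$ be a von Neumann algebra and $\fa\subseteq A$ a norm-closed two-sided ideal.
Then $A$, $\fa$ and $A/\fa$ are K-regular.
\end{thmX}

See Subsect.~\ref{ssec:proofs}.
In particular, the K-theory of these rings agrees with Weibel's homotopy K-theory, and finitely generated projective $A[t_1,\dots,t_p]$-modules are stably extended from $A$.
Examples include group von Neumann algebras, C*-algebras of compact groups, and the corona algebra $\prod_n \mathrm{M}_n(\C)/\bigoplus_n\mathrm{M}_n(\C)$.

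The closest earlier result is due to Efimov.
Von Neumann algebras are semihereditary, so his d\'evissage theorem \cite{Efi} gives $\NK_n(A)=0$ for $n\ge0$.
He also shows that the Nil groups of an abelian category can be nonzero in lower degrees, so a further input is needed there.
As far as we know, $\K_0$-regularity was not known for any $\mathrm{II}_1$ factor.

The argument also reaches C*-algebras whose size is controlled by one trace.
Let $\cK$ be the algebra of compact operators and $1_k\in A\otimes\cK$ the unit of $\mathrm{M}_k(A)$.
For a tracial state $\tau$ and a positive element $b\in A\otimes\cK$, put $d_\tau(b)=\lim_n(\tau\otimes\mathrm{Tr})(b^{1/n})$.

\begin{thmX}\label{thm:B}
Let $A$ be a unital C*-algebra of stable rank one with a tracial state $\tau$.
Assume that every positive $b\in A\otimes\cK$ with $d_\tau(b)<\infty$ is Cuntz subequivalent to $1_k$ for some $k$.
Then $A$ is K-regular.
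\end{thmX}

This is also proven in Subsect.~\ref{ssec:proofs}.
The comparison hypothesis holds if $A$ is simple, has strict comparison by traces, and has finitely many extreme tracial states: take for $\tau$ their average.
By \cite{Ror}, the theorem therefore applies to every finite simple unital exact $\mathcal{Z}$-stable C*-algebra with finitely many extreme traces.
These include the UHF algebras, the irrational rotation algebras and the Jiang--Su algebra $\mathcal{Z}$.
By \cite{DHR,AGKP} it applies to the reduced C*-algebra of the free group on $n\ge2$ generators.
We do not settle the conjecture for arbitrary C*-algebras; see Remark~\ref{rem:limits}.

The algebraic input for both theorems is a linearity property of Nil groups.
For a graded $\Q$-algebra $S$, let $\Ko(S)$ denote the part of weight one of $\K(S)\otimes\Q$ (Notation~\ref{notat:weight}).
A $\Q$-algebra $A$ is K-regular as soon as $\Ko(A[t])$ vanishes, and $A[t]$ is the tensor algebra $T_A(A)$ of the diagonal bimodule.

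\begin{thmX}\label{thm:C}
Let $R$ be a right regular coherent $\Q$-algebra.
Then the functor $P\mapsto\Ko(T_R(P))$ sends short exact sequences of left flat $R$-bimodules to fibre sequences.
\end{thmX}

See Theorem~\ref{thm:exact}.
Its proof combines results of Burklund--Levy \cite{BL}, Land--Tamme \cite{LT} and Efimov.
It follows Efimov's method of improving coconnectivity by a tower of deformed tensor algebras, and the statement is related to his question on the dual Goodwillie tower of this functor \cite[Sect.~1]{Efi}.

\subsection*{Outline}

Section~\ref{sec:nil} is purely algebraic.
We prove Theorem~\ref{thm:C} and use it to define groups $\F_n(R;P)$ for any bimodule $P$ over a semihereditary ring $R$.
Like Hochschild homology, these groups have long exact sequences and kill commutators.
Unlike Hochschild homology, they vanish for $n\ge1$.

In Section~\ref{sec:small} we exploit this by dimension shifting.
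We work with sequences in a von Neumann algebra, modulo sequences of small rank.
After adjoining finitely many central unitaries, we embed the bimodule into one where it consists of commutators.
A class of degree $n$ then becomes the boundary of a class of degree $n+1$.
The key point (Lemma~\ref{lem:key}) is that the cost in $L^2$-norm is an arbitrarily small power of the gain in rank, so the step can be repeated until the degree is positive.
The use of central parameters to shift the degree of Nil classes goes back to \cite{CHWW}, where K\"ahler differentials serve this purpose for commutative rings.

Section~\ref{sec:reg} contains the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.
By the preceding section, a Nil class has representatives whose ranks decrease faster than their norms increase.
This allows an Eilenberg swindle of finite total rank.

\subsection*{Notation and conventions}

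Rings are $\Q$-algebras, unital unless they are ideals.
In Section~\ref{sec:nil}, an \emph{algebra} is a dg algebra over $\Q$ and tensor products are derived; afterwards they are underived.
Modules are right modules unless stated otherwise, and degrees are homological.
We write $\K$ for nonconnective algebraic K-theory and $\K(R,I)$ for the fibre of $\K(R)\to\K(R/I)$.
\emph{Semihereditary} means left and right semihereditary.
Operator algebras are complex.

We use the excision theorem of Suslin--Wodzicki \cite{SW} in the following form.
If $I$ is a directed union of C*-algebras, or a polynomial ring over such a union, then $I$ is H-unital.
Hence $\K(R,I)$ is independent of the ring $R$ containing $I$ as an ideal, and we denote it by $\K(I)$.

\section{Nil groups with coefficients}\label{sec:nil}

\subsection{Weights}

\begin{notat}\label{notat:weight}
A \emph{graded algebra} is an algebra with an additional grading $S=\bigoplus_{w\ge0}S_w$, called the \emph{weight}.
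Let $\mu$ be the automorphism of $S$ which is multiplication by $2^w$ on $S_w$.
We define $\Ko(S)$ by inverting on $\K(S)\otimes\Q$ the operators $\mu-2^w$, for all $w\ge0$ with $w\ne1$.
We do the same for the relative K-theory of a graded ideal.
This localization preserves fibre sequences and filtered colimits.
Polynomial rings and tensor algebras $T_R(P)$ are graded so that $t$ and $P$ have weight one.
\end{notat}

The next lemma is a form of the action of Witt vectors on Nil groups \cite{Wei,Sti}.
We include a proof because we need it for dg algebras.

\begin{lem}\label{lem:weights}\leavevmode
\begin{enumerate}
\item
For a graded algebra $S$, the group $\K_n(S)\otimes\Q$ is the direct sum of the eigenspaces of $\mu$ for the eigenvalues $2^w$, $w\ge0$.
The eigenspace for $w=0$ is $\K_n(S_0)\otimes\Q$.
\item
If $A$ is a ring with $\Ko_n(A[t])=0$, then $\NK_n(A)=0$.
\end{enumerate}
\end{lem}

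\begin{proof}
First let $S$ be any algebra, and grade $S[t]$ by the powers of $t$.
Let $\cN$ be the bounded derived category of pairs $(V,f)$, with $V$ a finite-dimensional $\Q$-vector space and $f$ a nilpotent endomorphism.
Let $\Nil_n(S)$ be the kernel of the forgetful map $\K_n(\Perf(S)\otimes\cN)\to\K_n(S)$.
The projective line formula $\K(\Perf(S)\otimes\Perf(\mathbf{P}^1))\simeq\K(S)^{\oplus2}$ (see e.g. \cite[Subsect.~4.2]{CK}) and localization at infinity give $\NK_{n+1}(S)\simeq\Nil_n(S)$.
Under this isomorphism $\mu$ acts by $(V,f)\mapsto(V,2f)$.

Put $\Lambda_k=\Q[\epsilon]/(\epsilon^k)$ and let $\cN_k$ be the bounded derived category of finite $\Lambda_k$-modules.
Since $\cN=\varinjlim\cN_k$, a given class in $\Nil_n(S)$ comes from $\K_n(\Perf(S)\otimes\cN_k)$ for all large $k$.
A nilpotent $d\times d$ matrix $g$ over $\Lambda_k$ defines a functor $\cN_k\to\cN$, $(V,f)\mapsto(V^d,g(f))$.
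By additivity, its effect on our class depends only, and additively, on the class of $g$ in the Grothendieck group $\Z\oplus\NK_1(\Lambda_k)$ of nilpotent endomorphisms over $\Lambda_k$.
As $\mathrm{SK}_1(\Lambda_k[u])=\mathrm{SK}_1(\Q[u])=0$, that group is detected by $d$ and $\det(1-ug)$, hence by the traces of the powers $g^v$, $v\ge0$.
The operator $\mu^i$ is given by $g=2^i\epsilon$, with traces $2^{iv}\epsilon^v$.
Thus if the traces of $g$ are $c_v\epsilon^v$ with $c_v\in\Q$, then $g$ acts rationally as $q(\mu)$, for any polynomial $q$ with $q(2^v)=c_v$ for $0\le v<k$.

Taking for $g$ the empty matrix shows that our class is killed by $\prod_{v<k}(\mu-2^v)$.
Taking the $1\times1$ zero matrix, which kills $\Nil_n(S)$, shows that the eigenvalue $1$ does not occur.
This proves (i) for $S[t]$.
If $S$ is graded, the homomorphism $S\to S[t]$ sending $x\in S_w$ to $xt^w$ commutes with $\mu$.
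Its composite with $t\mapsto1$ is the identity, and its composite with $t\mapsto0$ is the projection to $S_0$.
This gives (i) in general.

For (ii), recall that $\NK_n(A)$ is a $\Q$-vector space \cite{Wei}.
Let $x$ be an eigenvector with eigenvalue $2^w$, $w\ge1$, and let $\phi$ be the operator $(V,f)\mapsto(V,f^w)$.
From $\phi\mu=\mu^w\phi$ we see that $\phi(x)$ has weight one, so $\phi(x)=0$.
The operator given by the companion matrix of $X^w-\epsilon^w$ factors through $\phi$.
It has $c_w=w$, so it sends $x$ to $wx$.
Hence $x=0$.
\end{proof}

\begin{cor}\label{cor:regular}
If $A$ is a ring with $\Ko(A[t])=0$, then $A$ is K-regular.
\end{cor}

\begin{proof}
All the groups $\NK_n(A)$ vanish, and this implies K-regularity by an observation of Davis \cite{Dav}.
Indeed, the Farrell--Jones conjecture holds for $\Z^p$ with coefficients in any ring \cite{Qui}.
The assembly map for the group $\Z$ is invertible when $\NK_*(A)=0$, so by transitivity the map $\K(A)\otimes(B\Z^p)_+\to\K(A[\Z^p])$ is invertible.
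By the fundamental theorem, the iterated Nil group $\mathrm{N}^p\K_n(A)$ is a summand of its cokernel on $\pi_n$.
\end{proof}

\subsection{Admissible algebras}

In this subsection and the next, $R$ is a right regular coherent ring.
Thus $\Perf(R)$ has a bounded t-structure whose heart consists of the finitely presented modules.

\begin{defn}
A complex of $R$-bimodules $P$ has \emph{amplitude $\le a$} if $X\otimes_RP$ is concentrated in degrees $\le a$ for every discrete module $X$.
A graded algebra $S$ with $S_0=R$ is \emph{admissible} if $S_{>0}$ has amplitude $\le-1$.
Morphisms of admissible algebras are the identity on $R$.
\end{defn}

\begin{rem}\label{rem:amplitude}
Let $S$ be admissible, and let $C$, $C'$ be $S$-bimodules of amplitudes $\le a$ and $\le a'$.
Then $C\otimes_SC'$ has amplitude $\le a+a'$.
Indeed, the bar construction filters it with graded pieces $C\otimes_R(S_{>0}[1])^{\otimes_Rk}\otimes_RC'$, $k\ge0$.
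\end{rem}

We will use the following two results.

\begin{thm}[Burklund--Levy, Efimov]\label{thm:cited}
Let $\Phi:\cC\to\cD$ be an exact functor of small idempotent-complete stable $\infty$-categories whose image generates $\cD$ as a thick subcategory.
Suppose that $\cC$ has a bounded t-structure.
\begin{enumerate}
\item
If $\Phi$ is fully faithful on the heart, then $\cD$ has a bounded t-structure for which $\Phi$ is t-exact \cite[Thm.~1.3]{BL}.
\item
Suppose that $\Phi$ is t-exact for a bounded t-structure on $\cD$, and let $n\ge1$.
Assume that, on objects of the heart, $\Phi$ is bijective on $\Ext^i$ for $i<n$ and injective on $\Ext^n$.
Then $\K_j(\cC)\to\K_j(\cD)$ is bijective for $j\ge-n$ and injective for $j=-n-1$ \cite[Thm.~1.3]{Efi}.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:heart}
In case (i), every object of $\cD^\heartsuit$ is an iterated extension of objects of $\Phi(\cC^\heartsuit)$.
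Indeed, induction on the length shows that such extensions are closed under kernels and cokernels.
The objects with homology of this form therefore make up a thick subcategory, and it contains the image of $\Phi$.
\end{rem}

\begin{lem}\label{lem:estimate}
Let $f:S\to S'$ be a morphism of admissible algebras whose cofibre $C$ has amplitude $\le-n$, with $n\ge1$.
Then $\Cofib\K(f)$ is concentrated in degrees $\le-n-1$.
\end{lem}

\begin{proof}
For finitely presented $R$-modules $X$ and $Y$ we have
\[
\map_S(X\otimes_RS,Y\otimes_RS)\simeq\map_R(X,Y)\oplus\map_R(X,Y\otimes_RS_{>0}),
\]
and the last summand is in degrees $\le-1$.
So Theorem~\ref{thm:cited}(i) applies to $\Perf(R)\to\Perf(S)$, and likewise for $S'$.
By Remark~\ref{rem:heart}, base change along $f$ is t-exact.
On the mapping spectrum above it has cofibre $\map_R(X,Y\otimes_RC)$, which is in degrees $\le-n$.
By the same remark this bound holds for all pairs of objects in the heart of $\Perf(S)$.
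Now apply Theorem~\ref{thm:cited}(ii).
\end{proof}

\subsection{Exactness}

In this subsection we prove the following statement, which contains Theorem~\ref{thm:C}.

\begin{thm}\label{thm:exact}
The functor $P\mapsto\Ko(T_R(P))$, defined on complexes of $R$-bimodules of amplitude $\le0$, preserves finite limits.
\end{thm}

\begin{constr}\label{constr:odot}
Let $f:S\to S'$ be a morphism of graded algebras and put $E=S\times_{S'}S$.
By the main theorem of \cite{LT}, the pullback square defining $E$ factors through a commutative square of algebras
\begin{equation}\label{eq:LT}
\begin{array}{ccc}
E&\longrightarrow&S\\
\downarrow&&\downarrow\\
S&\longrightarrow&S^\odot
\end{array}
\end{equation}
by means of a morphism $f^\odot:S^\odot\to S'$.
The square \eqref{eq:LT} becomes cartesian after applying $\K$, and it identifies $S^\odot$ with $S\otimes_ES$ as a bimodule.
By construction, $\Perf(S^\odot)$ is obtained from the perfect modules over $\left(\begin{smallmatrix}S&S'\\0&S\end{smallmatrix}\right)$ by inverting the map between the two standard projectives given by $1\in S'$.
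This element has weight zero, so the whole diagram is graded.
\end{constr}

\begin{prop}\label{prop:weight two}
Let $f:S\to S'$ be a morphism of admissible algebras whose cofibre has amplitude $\le-1$ and is concentrated in weights $\ge2$.
Then $\Ko(f)$ is invertible.
\end{prop}

\begin{proof}
Say that such a morphism has \emph{level $n$} if its cofibre $C$ has amplitude $\le-n$.
Let $d(n)\in\Z\cup\{-\infty\}$ be the supremum of the degrees in which $\Cofib\Ko(f)$ is nonzero, as $f$ ranges over the morphisms of level $n\ge1$.
Lemma~\ref{lem:estimate} gives $d(n)\le-n-1$.
We will show that
\begin{equation}\label{eq:doubling}
d(n)\le d(2n+1)+1.
\end{equation}
It follows that $d(1)\le k-2^{k+1}$ for all $k$, which proves the proposition.

Let $f$ have level $n$ and apply Construction~\ref{constr:odot}.
The diagonal $S\to E$ gives a decomposition $E\simeq S\oplus J$ of $S$-bimodules, with $J=C[-1]$.
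It is a section of both projections, so the two maps $S\to S^\odot$ agree, and \eqref{eq:LT} yields
\[
\Cofib\Ko(S\to S^\odot)\simeq\Sigma\Cofib\Ko(S\to E).
\]
Factor the diagonal as $S\to T_S(J)\xrightarrow{g}E$, with the weights inherited from $S$ and $J$.
The cofibre of $g$ is $\bigoplus_{k\ge2}J^{\otimes_Sk}[1]$.
By Remark~\ref{rem:amplitude}, $g$ is a morphism of admissible algebras of level $2n+1$.

The map $\Ko(S)\to\Ko(T_S(J))$ is invertible.
Indeed, besides the weight $w$, the algebra $T_S(J)$ carries the tensor degree $a$, and $b=w-2a$ is a nonnegative grading because $J$ has weights $\ge2$.
Lemma~\ref{lem:weights}(i) applies to both $a$ and $b$.
It shows that on the complement of $\K_*(S)\otimes\Q$, the operator $\mu$ has eigenvalues $2^{2a+b}$ with $a\ge1$.
We conclude that
\begin{equation}\label{eq:one step}
\Cofib\Ko(S\to S^\odot)\simeq\Sigma\Cofib\Ko(g)
\end{equation}
is concentrated in degrees $\le d(2n+1)+1$.

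The bar construction relative to $S$ filters $S^\odot\simeq S\otimes_ES$ with graded pieces $(J[1])^{\otimes_Sk}=C^{\otimes_Sk}$, $k\ge0$.
The part $k\le1$ is the cofibre of the difference $J\to S$ of the two projections, and $f^\odot$ maps it isomorphically to $S'$.
So $S^\odot$ is admissible, and the cofibre of $f^\odot$ is filtered by the $C^{\otimes_Sk}[1]$ with $k\ge2$.
Thus $f^\odot$ has level $2n-1\ge n$, and the lowest weight of its cofibre is at least twice that of $C$.
Iterating, we write $S'$ as the colimit of a tower $S\to S^\odot\to(S^\odot)^\odot\to\cdots$.
The bound from \eqref{eq:one step} applies to every step, and \eqref{eq:doubling} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The functor is reduced.
By the dual of \cite[Prop.~1.4.2.13]{Lur}, it is enough to show that it preserves the cartesian squares exhibiting $P[-1]$ as $0\times_P0$.

Apply Construction~\ref{constr:odot} to the inclusion of $R$ in the trivial square-zero extension $R\oplus P$, with $P$ in weight one.
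Here $E=R\oplus P[-1]$.
A module over the triangular matrix algebra on which $1$ acts invertibly is an $R$-module $X$ with a map $X\otimes_RP\to X$, so that $R^\odot=T_R(P)$.
In weight one, \eqref{eq:LT} is the square exhibiting $P[-1]$ as $0\times_P0$.
By adjunction, the corresponding square of tensor algebras is obtained from \eqref{eq:LT} by composing with
\[
T_R(P[-1])\to R\oplus P[-1].
\]
This morphism of admissible algebras has cofibre $\bigoplus_{k\ge2}(P[-1])^{\otimes_Rk}[1]$.
It is therefore inverted by $\Ko$, by Proposition~\ref{prop:weight two}.
\end{proof}

\subsection{Semihereditary rings}

\begin{defn}
A \emph{pair} $(R,P)$ consists of a ring and a discrete bimodule over it.
A morphism $(\rho,\varphi):(R,P)\to(R',P')$ consists of a ring homomorphism $\rho$ and a homomorphism of $R$-bimodules $\varphi$.
We put
\[
\F(R;P)=\Sigma\Ko(T_R(P[-1])),\qquad\F_n=\pi_n\F.
\]
This functor of pairs commutes with filtered colimits.
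\end{defn}

\begin{prop}\label{prop:F}
On pairs whose rings are semihereditary, $\F$ has the following properties.
\begin{enumerate}
\item
A short exact sequence of bimodules induces a long exact sequence of groups $\F_n$, naturally in the ring and the sequence.
\item
$\F_n(R;P)=0$ for $n\ge1$.
\item
If $P$ is left flat, then $\F(R;P)\simeq\Ko(T_R(P))$.
\item
For fixed $\rho$, the map $(\rho,\varphi)_*$ on $\F_n$ is additive in $\varphi$.
It is zero if $\varphi=q-\lambda q\lambda^{-1}$, where $q:P\to P'$ is a homomorphism of $R$-bimodules and $\lambda$ is a central unit of $R'$.
\end{enumerate}
\end{prop}

\begin{proof}
A semihereditary ring is regular coherent of weak dimension $\le1$.
So $P[-1]$ has amplitude $\le0$, and (i) and (iii) follow from Theorem~\ref{thm:exact}.
That theorem also gives $\F(R;P)\simeq\Sigma^2\Ko(T_R(P[-2]))$.
Lemma~\ref{lem:estimate} for $R\to T_R(P[-2])$, with $n=1$, then proves (ii).

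For (iv), the map $(\rho,\varphi)_*$ factors through $\F_n(R;P')$, and $\F_n(R;-)$ is additive by (i).
Conjugation by $\lambda$ on $P'$ induces an inner automorphism of $T_{R'}(P'[-1])$, which acts trivially on K-groups.
\end{proof}

\section{Sequences of small rank}\label{sec:small}

\subsection{The vanishing theorem}

\begin{notat}\label{notat:M}
Fix a von Neumann algebra $M$, a von Neumann subalgebra $Z$ of its centre, a normal tracial conditional expectation $\tr:M\to Z$, and a two-sided ideal $\fm\subseteq M$.
Extend $\tr$ to matrices by summing over the diagonal.
Write $s(y)$ for the range projection of $y$, and put
\[
\rk(y)=\|\tr s(y)\|,\qquad\|y\|_2=\|\tr(y^*y)\|^{1/2}.
\]
Both are subadditive and invariant under adjoints.
They satisfy $\rk(ayb)\le\rk(y)$ and $\|ayb\|_2\le\|a\|\|y\|_2\|b\|$.
\end{notat}

\begin{defn}\label{defn:small}
Let $U$ be the ring of all sequences $y=(y_j)_{j\ge0}$ in $M$, and $B\subseteq U$ the von Neumann algebra of bounded sequences.
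Call $y$ \emph{small} if $\rk(y_j)=O(16^{-j})$.
Let $I\subseteq B$ be the ideal of small bounded sequences.
For $\alpha\ge1$, let $L_\alpha\subseteq U$ be the $B$-bimodule of sequences in $\fm$ with $\|y_j\|_2=O(\alpha^j)$.
For any $B$-bimodule $X$, write $\ol X=X/(IX+XI)$.
\end{defn}

\begin{lem}\label{lem:flat}\leavevmode
\begin{enumerate}
\item
The ring $\ol B=B/I$ is semihereditary, and the functor $X\mapsto\ol X$ is exact.
\item
Let $X\subseteq U$ be a sub-bimodule.
Then $\ol X$ is the quotient of $X$ by its small elements.
It is flat over $\ol B$ on both sides, and the multiplication maps $\ol X{}^{\otimes w}\to\ol U$ on its tensor powers over $\ol B$ are injective.
\end{enumerate}
\end{lem}

\begin{proof}
Finitely many small sequences have a common two-sided unit in $I$, namely the supremum of their left and right supports.
This gives the description of $\ol X$ in (ii).
It also shows that $\ol B$ is flat over $B$ on both sides, whence the exactness.
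By flatness, a finitely generated one-sided ideal of $\ol B$ is the base change of such an ideal of $B$.
It is therefore projective, as von Neumann algebras are semihereditary \cite[Thm.~6.7]{Luc}.

Given $y^1,\dots,y^c\in U$, the element $h=(1+\sum(y^\nu)^*y^\nu)^{1/2}$ is invertible in $U$, and each $y^\nu$ lies in $Bh$.
So $\ol U$ is a directed union of free left modules $\ol Bh$.
It is thus left flat, and by symmetry right flat.
Every element of $\ol U\otimes_{\ol B}\ol U$ has the form $x\otimes h$, so multiplication is injective on it.
The rest of (ii) follows, because submodules of flat modules over a semihereditary ring are flat.
\end{proof}

The rest of the section is devoted to the following result.

\begin{thm}\label{thm:vanishing}
For $1\le\alpha<\beta$ and $n\in\Z$, the map $\F_n(\ol B;\ol L_\alpha)\to\F_n(\ol B;\ol L_\beta)$ is zero.
\end{thm}

\begin{cor}\label{cor:vanishing}
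Let $L=\bigcup_{\alpha<3/2}L_\alpha$, and consider the graded subring $\bigoplus_{w\ge0}\ol L{}^wt^w$ of $\ol U[t]$, where $\ol L{}^0=\ol B$.
Then $\Ko$ vanishes on this ring.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:flat}(ii) the ring is $T_{\ol B}(\ol L)$.
By Proposition~\ref{prop:F}(iii), its $\Ko$ is the colimit of the spectra $\F(\ol B;\ol L_\alpha)$.
\end{proof}

\subsection{Auxiliary variables}

\begin{notat}\label{notat:variables}
Fix $\alpha\ge1$ and an integer $r\ge1$.
Put $n_j=\lceil16^{j/r}\rceil$ and $\Gamma_j=(\Z/n_j)^r$, so that $|\Gamma_j|\ge16^j$.
For $m\ge0$, consider the von Neumann algebra of functions $\Gamma_j^m\to M$ of variables $k_1,\dots,k_m\in\Gamma_j$.
We give it the $Z$-valued trace obtained by averaging $\tr$ over $\Gamma_j^m$.
Using this algebra in the $j$th place, Definition~\ref{defn:small} produces a ring $B^m$, an ideal $I^m$, and a bimodule $L^m$ of $\fm$-valued sequences with $\|y_j\|_2=O(\alpha^j)$.
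Lemma~\ref{lem:flat} holds for these with the same proof.
We have $(B^0,I^0,L^0)=(B,I,L_\alpha)$, and each triple is included in the next as the functions independent of the last variable.

Choose primitive $n_j$th roots of unity $\zeta_j$.
For $1\le i\le m$ and $1\le a\le r$, let $\lambda_{ia}\in B^m$ be the central unitary whose $j$th term is the function $\zeta_j^{k_{ia}}$, where $k_{ia}$ is the $a$th coordinate of $k_i$.
Let $\delta\in B$ be the central element $(1/n_j)_j$.
\end{notat}

The next lemma is the analytic core of the paper.
It says that, on any finite set of vectors and up to small rank, multiplication by $\delta$ is a sum of $r$ commutators.

\begin{lem}\label{lem:key}
Let $1\le i\le m$ and $y^1,\dots,y^c\in L^m$.
There exist a projection $e\in I^m$ and additive maps $\theta_1,\dots,\theta_r:L^m\to L^m$ with the following properties.
\begin{enumerate}
\item
Each $\theta_a$ commutes with right multiplication by the elements of $B^m$ that are independent of $k_i$.
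\item
For $y\in\{y^1,\dots,y^c\}$ we have
\[
\sum_{a=1}^r\big(\theta_a(y)-\lambda_{ia}^{-1}\theta_a(\lambda_{ia}y)\big)=\delta(1-e)y.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix $j$ and the values of all variables other than $k_i$, and write $n=n_j$ and $\Gamma=\Gamma_j$.
An element of $L^m$ then gives a column vector in $\fm^\Gamma$.
The given elements form a $\Gamma\times c$ matrix $Y$.
Let $\Pi\in\mathrm{M}_\Gamma(M)$ be its range projection.
It is equivalent to a projection in $\mathrm{M}_c(M)$, so $\tr(\Pi)\le c$.

Let $D$ be the diagonal part of $\Pi$, and let $e$ be the spectral projection of $D$ for the interval $(1/2,1]$.
This is a diagonal matrix, which we regard as a function of $k_i$.
From $e\le2D$ we get
\[
\frac1{|\Gamma|}\sum_{k\in\Gamma}\tr e(k)\le\frac{2c}{|\Gamma|}\le2c\cdot16^{-j}.
\]
As $j$ and the other variables vary, these projections therefore define an element $e\in I^m$.

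On the range of $1-e$, the operator $1-D$ has an inverse of norm $\le2$.
Put
\[
\Theta=(1-D)^{-1}(1-e)(\Pi-D).
\]
Then $\|\Theta\|\le2$ and the diagonal part of $\Theta$ is zero.
Since $\Pi Y=Y$, we have $\Theta Y=(1-e)Y$.

Regard $\lambda_{ia}$ as a diagonal matrix, and let $\gamma_a(X)=\lambda_{ia}^{-1}X\lambda_{ia}$ for $X\in\mathrm{M}_\Gamma(M)$.
The averages $E_a=n^{-1}\sum_{v=0}^{n-1}\gamma_a^v$ are commuting contractions, and their product takes a matrix to its diagonal part.
Hence $\Theta=\sum_a(1-E_a)E_1\cdots E_{a-1}\Theta$.
Define
\[
\theta_a=\frac1{n^2}\sum_{0\le u<v<n}\gamma_a^uE_1\cdots E_{a-1}\Theta.
\]
Then $\|\theta_a\|\le1$, and $(1-\gamma_a)\sum_{u<v}\gamma_a^u=1-\gamma_a^v$ gives
\begin{equation}\label{eq:theta}
\sum_a\big(\theta_a-\gamma_a(\theta_a)\big)=\frac1n\Theta.
\end{equation}
For a column $y\in\fm^\Gamma$, the column $\theta_ay$ lies in $\fm^\Gamma$ and satisfies $(\theta_ay)^*(\theta_ay)\le y^*y$.
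So left multiplication by these matrices, for all $j$ and all values of the other variables, defines a map $\theta_a:L^m\to L^m$.
It satisfies (i), and (ii) follows by applying \eqref{eq:theta} to $Y$.
\end{proof}

We will also need to remove the auxiliary variables.

\begin{lem}\label{lem:evaluation}
The map $\F_n(\ol B{}^0;\ol L{}^0)\to\F_n(\ol B{}^m;\ol L{}^m)$ is injective.
\end{lem}

\begin{proof}
Consider the sequences $\omega$ of functions $\omega_j:\Gamma_j^m\to Z$ such that $\omega_j\ge1$ and the averages of the $\omega_j$ are bounded uniformly in $j$.
They form a directed set under the pointwise order.
Let $I_\omega\subseteq I^m$ and $L_\omega\subseteq L^m$ consist of the elements $y$ for which there is a constant $C$ with
\[
\tr s(y_j(k))\le C\,16^{-j}\omega_j(k),\quad\text{resp.}\quad\tr\big(y_j(k)^*y_j(k)\big)\le C\alpha^{2j}\omega_j(k),
\]
for all $j$ and all $k\in\Gamma_j^m$.
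These are sub-bimodules, with unions $I^m$ and $L^m$.
Hence $(\ol B{}^m,\ol L{}^m)$ is the filtered colimit of the pairs
\[
\big(B^m/I_\omega,\ L_\omega/(I_\omega L_\omega+L_\omega I_\omega)\big).
\]
Each of these receives a morphism from $(\ol B{}^0,\ol L{}^0)$, and it is enough to find a retraction for it.

Let $C'$ bound the averages of the $\omega_j$.
In the commutative von Neumann algebra $Z$ we have $\min_k\omega_j(k)\le C'$.
So there are projections $z_{j,k}\in Z$ with $\sum_kz_{j,k}=1$ and $z_{j,k}\omega_j(k)\le C'$.
The map $y\mapsto(\sum_kz_{j,k}y_j(k))_j$ is multiplicative and is the identity on constant functions.
It sends $B^m$ to $B^0$.
Since $\tr$ is $Z$-linear, it also sends $I_\omega$ to $I^0$ and $L_\omega$ to $L^0$.
\end{proof}

\subsection{Dimension shifting}

\begin{constr}\label{constr:shift}
For a $B^m$-bimodule $X$ and $1\le i\le m$, define homomorphisms of bimodules
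\[
\nabla_{ia}(x)=x-\lambda_{ia}x\lambda_{ia}^{-1},\qquad\nabla_i=(\nabla_{ia})_a:X\to X^{\oplus r},
\]
and let $C_i(X)$ be the cokernel of $\nabla_i$.
For $0\le i\le m$, let $B^m_i\subseteq B^m$ be the subring of elements independent of $k_1,\dots,k_i$.
Thus $B^m_0=B^m$ and $B^m_m=B$.
Consider the $B^m$-bimodules
\[
Q^m_i=L^m\otimes_{B^m_i}B^m,\qquad H^m_i=C_i\cdots C_1(Q^m_i),\qquad G^m_i=C_{i-1}\cdots C_1(Q^m_i),
\]
the last for $i\ge1$.
We have $H^m_0=L^m$ and $H^m_i=C_i(G^m_i)$.
The projection $Q^m_i\to Q^m_{i-1}$ induces a map $p:G^m_i\to H^m_{i-1}$.
Finally put
\[
X^m_i=\coker\Big((\delta p,-\nabla_i):G^m_i\to H^m_{i-1}\oplus(G^m_i)^{\oplus r}\Big).
\]
For fixed $i$, all these objects and maps are functorial in $m\ge i$.
\end{constr}

\begin{prop}\label{prop:ses}
For $1\le i\le m$, the sequence of $\ol B{}^m$-bimodules
\begin{equation}\label{eq:ses}
0\to\ol H{}^m_{i-1}\to\ol X{}^m_i\to\ol H{}^m_i\to0
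\end{equation}
is exact.
\end{prop}

\begin{proof}
The map $H^m_{i-1}\to X^m_i$ has cokernel $H^m_i$ and kernel $N=\delta p(\ker\nabla_i)$.
By Lemma~\ref{lem:flat}(i), it is enough to show that $N=I^mN$.

Let $x\in G^m_i$ with $\nabla_i(x)=0$.
It is represented by a finite tuple of finite sums of tensors $y\otimes b\in Q^m_i$.
Apply Lemma~\ref{lem:key} to the finitely many $y$ that occur.
By part (i) of that lemma, $\theta_a\otimes1$ is a well-defined additive endomorphism of $Q^m_i$, and it commutes with $\nabla_l$ for $l<i$.
So it induces an additive endomorphism $\theta_a$ of $G^m_i$.

The central element $\lambda_{ia}$ belongs to $B^m_{i-1}$, so it can be moved across the tensor sign in $Q^m_{i-1}$.
For each of the chosen tensors, the image of $\sum_a(\theta_a\otimes1)\nabla_{ia}(y\otimes b)$ in $Q^m_{i-1}$ is therefore
\[
\sum_a\big(\theta_a(y)\otimes b-\theta_a(\lambda_{ia}y)\otimes\lambda_{ia}^{-1}b\big)=\delta(1-e)y\otimes b.
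\]
It follows that $(1-e)\delta p(x)=\sum_ap\,\theta_a\nabla_{ia}(x)=0$.
Thus $\delta p(x)=e\,\delta p(x)$ lies in $I^mN$.
\end{proof}

\begin{lem}\label{lem:dies}
Let $\iota:H^{i-1}_{i-1}\to H^i_{i-1}\to X^i_i$ be the canonical map.
Then $\delta\iota$ induces the zero map $\F_n(\ol B{}^{i-1};\ol H{}^{i-1}_{i-1})\to\F_n(\ol B{}^i;\ol X{}^i_i)$ for all $n$.
\end{lem}

\begin{proof}
The map $Q^{i-1}_{i-1}=L^{i-1}\otimes_BB^{i-1}\to L^i\otimes_BB^i=Q^i_i$ induces a homomorphism of $B^{i-1}$-bimodules $\psi:H^{i-1}_{i-1}\to G^i_i$, and $p\psi$ is the canonical map to $H^i_{i-1}$.
Let $q_a$ be $\psi$ followed by the map from the $a$th copy of $G^i_i$ to $X^i_i$.
The relations defining $X^i_i$ give
\[
\delta\iota=\sum_a\big(q_a-\lambda_{ia}q_a\lambda_{ia}^{-1}\big).
\]
Now apply Proposition~\ref{prop:F}(iv).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}}

Choose $m\ge1$ with $n+m\ge1$, and then $r$ so large that $16^{m/r}\alpha\le\beta$.
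Let $x_0\in\F_n(\ol B;\ol L_\alpha)$.
We construct classes
\[
x_i\in\F_{n+i}(\ol B{}^i;\ol H{}^i_i),\qquad1\le i\le m.
\]
Given $x_{i-1}$, the image of $\delta x_{i-1}$ in $\F_{n+i-1}(\ol B{}^i;\ol H{}^i_{i-1})$ dies in $\ol X{}^i_i$ by Lemma~\ref{lem:dies}.
So it is the boundary of some $x_i$ in the long exact sequence of \eqref{eq:ses}.
The last class $x_m$ is zero by Proposition~\ref{prop:F}(ii).

Now map each $x_i$ to $\F_{n+i}(\ol B{}^m;\ol H{}^m_i)$.
The relations $\partial x_i=\delta x_{i-1}$ persist by naturality.
Left multiplication by $\delta$ is a natural endomorphism of bimodules, so it commutes with the boundary maps.
Hence $\delta^mx_0=\partial\cdots\partial x_m=0$ in $\F_n(\ol B{}^m;\ol L{}^m)$.
By Lemma~\ref{lem:evaluation}, $\delta^mx_0=0$ already in $\F_n(\ol B;\ol L_\alpha)$.

Since $n_j\le2\cdot16^{j/r}$, multiplication by $\delta^{-m}$ maps $L_\alpha$ into $L_\beta$.
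So the inclusion $L_\alpha\to L_\beta$ factors through multiplication by $\delta^m$ on $L_\alpha$, and it kills $x_0$.
\qed

\section{K-regularity}\label{sec:reg}

\subsection{Density and comparison}

\begin{notat}\label{notat:A}
Keep Notation~\ref{notat:M}.
Let $A$ be a unital C*-algebra, $\fa\subseteq A$ a closed ideal, and $\pi:A\to M$ a unital $*$-homomorphism with $\pi(\fa)\subseteq\fm$.
Let $\cM$ be the multiplier algebra of $A\otimes\cK$, and extend $\pi$ to $\cM\to M\mathbin{\bar\otimes}\mathcal{B}(\ell^2)$.
Say that $b\in A\otimes\cK$ has \emph{finite rank} if $\tr s(\pi(b))$ is bounded.
The elements of finite rank in $\fa\otimes\cK$ form an ideal $\fb$ of $\cM$, which is a directed union of hereditary C*-subalgebras.
We embed $\fa$ in $\fb$ as the upper left corner.

We will consider two conditions.
\begin{itemize}
\item[(D)]
For every $y\in M$ and $\eta>0$ there is $a\in A$ with $\|a\|\le2\|y\|$ and $\rk(y-\pi(a))\le\eta$.
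If $y\in\fm$, then $a$ can be chosen in $\fa$.
\item[(C)]
Every positive $b\in A\otimes\cK$ of finite rank can be written as $c^*c$, with $c\in1_k(A\otimes\cK)$ for some $k$.
\end{itemize}
\end{notat}

\begin{thm}\label{thm:main}
If \textup{(D)} and \textup{(C)} hold, then $\Ko(\fa[t])=0$.
\end{thm}

This follows at once from the next two statements.

\begin{prop}\label{prop:swindle}
If \textup{(D)} holds, then the map $\Ko_n(\fa[t])\to\Ko_n(\fb[t])$ is zero for all $n$.
\end{prop}

\begin{lem}\label{lem:injective}
If \textup{(C)} holds, then the map $\K_n(\fa[t])\to\K_n(\fb[t])$ is injective for all $n$.
\end{lem}

\begin{proof}
The ring $\fb$ is the directed union of the C*-algebras $\fb_b=(\fa\otimes\cK)\cap\ol{b(A\otimes\cK)b}$, where $b\ge1_1$ has finite rank and the bar denotes norm closure.
It is enough to prove injectivity with $\fb_b$ in place of $\fb$.
Write $b=c^*c$ as in (C), and let $c=v|c|$ be the polar decomposition in the bidual.
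Conjugation by $v$ is a $*$-homomorphism $\fb_b\to\mathrm{M}_k(\fa)$.
Its restriction to $\fa$ is $a\mapsto uau^*$, where $u=v1_1$ is an isometry in $\mathrm{M}_{k\times1}(A)$.
By Morita invariance this induces an isomorphism $\K(A[t],\fa[t])\to\K(\mathrm{M}_k(A)[t],\mathrm{M}_k(\fa)[t])$.
\end{proof}

\subsection{The swindle}

In this subsection we assume (D) and prove Proposition~\ref{prop:swindle}.

\begin{constr}
Let $R$ be the C*-algebra of bounded sequences in $A$.
Call a sequence in $A$ \emph{small} if its image under $\pi$ is small.
With $L$ as in Corollary~\ref{cor:vanishing}, consider the $R$-bimodule
\[
P=\Big\{y\in\prod_{j\ge0}\fa\ :\ \|y_j\|=O(6^j),\ \pi(y)\in L\Big\}.
\]
Let $P^w$ be the additive span of the $w$-fold products of elements of $P$.
Form the graded ring
\[
S=R\oplus\bigoplus_{w\ge1}P^wt^w,
\]
and let $J\subseteq S$ be the ideal spanned by the elements $yt^w$ with $w\ge1$ and $y$ small.
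\end{constr}

\begin{lem}\label{lem:lift}
The map $\Ko(S,J)\to\Ko(S)$ is invertible.
\end{lem}

\begin{proof}
By (D), the map $R\to\ol B$ is surjective.
Its kernel $I_A$ is the directed union of the hereditary C*-subalgebras generated by its positive elements.

The map $P\to\ol L$ is also surjective.
Indeed, given $y\in L$, let $y'_j$ be $y_j$ multiplied on the right by the spectral projection of $|y_j|$ for $[0,6^j]$.
Chebyshev's inequality gives
\[
\rk(y_j-y'_j)\le36^{-j}\|y_j\|_2^2=O(16^{-j}).
\]
By (D) there are $a_j\in\fa$ with $\|a_j\|\le2\cdot6^j$ and $\rk(y'_j-\pi(a_j))\le36^{-j}$.
Then $\|y'_j-\pi(a_j)\|_2\le3$.
So $a$ belongs to $P$, and it has the same image as $y$ in $\ol L$.

It follows that $S/J=R\oplus\bigoplus_{w\ge1}\ol L{}^wt^w$.
In this ring $I_A$ is an ideal, and the quotient is the ring of Corollary~\ref{cor:vanishing}.
By excision the relative term is $\K(I_A)$, on which $\mu$ acts trivially.
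Hence $\Ko(S/J)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:swindle}]
Put $S_c=A\oplus t\fa[t]$.
Its quotient by $\fa[t]$ is concentrated in weight zero, so $\Ko(\fa[t])\simeq\Ko(S_c)$.
Since $\fa^w=\fa$, the constant sequences define a graded homomorphism $\kappa:S_c\to S$.
Evaluation at $j=0$ is a retraction $\varepsilon:S\to S_c$, and it sends $J$ into $\fa[t]$.
The shift $(y_j)\mapsto(y_{j+1})$ defines a graded endomorphism $\sigma$ of $S$ with $\sigma(J)\subseteq J$ and $\sigma\kappa=\kappa$.

Let $x\in\Ko_n(\fa[t])$.
By Lemma~\ref{lem:lift}, the class $\kappa_*x$ has a unique lift $z\in\Ko_n(S,J)$.
It satisfies
\begin{equation}\label{eq:z}
\varepsilon_*z=x,\qquad\sigma_*z=z,\qquad\mu_*z=2z,
\end{equation}
the last two by uniqueness.

Identify $\cM$ with the algebra of adjointable operators on the Hilbert $A$-module $\mathcal{H}=\bigoplus_{j\ge0}A^{\oplus8^j}$.
Define a graded homomorphism $\Phi:S\to\cM[t]$ by
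\[
\Phi(yt^w)=\Big(\bigoplus_{j\ge0}\big(8^{-jw}y_j\big)^{\oplus8^j}\Big)t^w.
\]
The $j$th block has norm $O((6/8)^{jw})$.
So the operator is bounded, and it lies in $\fa\otimes\cK$ when $w\ge1$.
If in addition $y$ is small, it has finite rank, because $\sum_j8^j16^{-j}<\infty$.
Thus $\Phi(J)\subseteq\fb[t]$, and we obtain $\Phi_*:\Ko_n(S,J)\to\Ko_n(\fb[t])$.

Splitting off the block $j=0$ gives an isomorphism $\mathcal{H}\simeq A\oplus\mathcal{H}^{\oplus8}$, under which
\[
\Phi\simeq\varepsilon\oplus(\Phi\circ\sigma\circ\mu^{-3})^{\oplus8}.
\]
This decomposes the base change functor $\Perf(S)\to\Perf(\cM[t])$ as a direct sum, compatibly with reduction modulo $J$ and $\fb[t]$.
By additivity and \eqref{eq:z}, we get in $\Ko_n(\fb[t])$ the equality
\[
\Phi_*z=x+8\cdot2^{-3}\,\Phi_*z.
\]
Hence the image of $x$ is zero.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{ssec:proofs}

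\begin{proof}[Proof of Theorem~\ref{thm:A}]
Write $A=M\times M'$ with $M$ finite and $M'$ properly infinite; either factor may be zero.
Let $\pi$ be the projection to $M$, let $\tr$ be the centre-valued trace of $M$, and put $\fm=\pi(\fa)$.
Condition (D) is clear.

We check (C) on each factor.
Let $b\in M\otimes\cK$ be positive with $\tr s(b)\le k$.
By comparison of projections there is a partial isometry $v\in M\mathbin{\bar\otimes}\mathcal{B}(\ell^2)$ with $v^*v=s(b)$ and $vv^*\le1_k$.
For positive $b\in M'\otimes\cK$ such a $v$ exists with $k=1$, since $M'$ contains a sequence of isometries with orthogonal ranges.
In both cases $c=vb^{1/2}$ is the norm limit of the finite matrices $1_kv1_lb^{1/2}1_l$.
So it has the form required in (C).

Theorem~\ref{thm:main}, applied to the ideals $\fa$ and $A$, gives $\Ko(\fa[t])=\Ko(A[t])=0$.
Hence also $\Ko((A/\fa)[t])=0$.
By Corollary~\ref{cor:regular}, $A$ and $A/\fa$ are K-regular, and then so is $\fa$ by excision.
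\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\pi$ be the GNS representation of $\tau$ and let $M=\pi(A)''$.
Take $Z=\C$, let $\tr$ be the normal extension of $\tau$, and put $\fa=A$ and $\fm=M$.

Let $y\in M$ and $\eta>0$.
The noncommutative Lusin theorem \cite[Thm.~II.4.15]{Tak} provides $a\in A$ and a projection $e\in M$ with $\|a\|\le2\|y\|$, $\tau(1-e)<\eta$ and $ye=\pi(a)e$.
This gives (D).

For C*-algebras of stable rank one, Cuntz subequivalence of $b$ to $1_k$ is equivalent to the existence of an isometric embedding of the closed range of $b$ into the Hilbert module $A^{\oplus k}$ \cite[Thm.~3]{CEI}.
Composing $b^{1/2}$ with such an embedding gives the element $c$ required in (C).
We conclude by Theorem~\ref{thm:main} and Corollary~\ref{cor:regular}.
\end{proof}

\begin{rem}\label{rem:limits}
Condition (D) holds for every tracial state $\tau$ on every unital C*-algebra $A$.
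So Proposition~\ref{prop:swindle} always shows that classes in $\Ko_*(A[t])$ die over the ideal of elements of $A\otimes\cK$ of finite $\tau$-rank.
Two things separate this from the full conjecture.
One is the comparison property (C).
The other is that the evaluation point in Lemma~\ref{lem:evaluation} depends on the trace, and we can only patch these choices by central projections.
For instance, our argument does not cover all AF algebras with infinitely many extreme traces.
\end{rem}

\end{document}
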